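\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\del}{\delta}
\newcommand{\Del}{\Delta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\bs}{\backslash}
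\newcommand{\lra}{\longrightarrow}
\newcommand{\nil}{\varnothing}
\newcommand{\conj}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\MU}{MU}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Chern numbers of negatively curved projective varieties and hyperbolization in complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Chern numbers of compact K\"ahler manifolds of negative sectional curvature, and prove that they satisfy no relation in any dimension $n \ge 2$. More precisely, there is an open cone in $\MU_{2n} \otimes \bbR$ in which every rational ray contains the class of a connected smooth projective variety with a negatively curved K\"ahler metric. These varieties therefore span rational complex cobordism, which has dimension the number of partitions of $n$. For $n \ge 4$, the examples in the literature span a subspace of dimension at most $n$.

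Our varieties are covers of arithmetic ball quotients branched over totally geodesic divisors that cross orthogonally. The geometric part of the proof shows that every such cover, in any dimension, has a K\"ahler metric of very strongly negative curvature.
\end{abstract}

\section{Introduction}\label{sec:Intro}

Negative curvature places no restriction on the cobordism class of a Riemannian manifold. Following the hyperbolization procedures of Gromov \cite{Gromov}, Davis--Januszkiewicz \cite{DJ}, and Charney--Davis \cite{CD}, Ontaneda proved that every closed smooth manifold of dimension at least two is cobordant to one of negative sectional curvature \cite{Ontaneda}. On the algebraic side, Milnor's answer to a question of Hirzebruch shows that smooth projective varieties generate the complex cobordism group $\MU_{2n}$; see \cite{HirzebruchICM, Stong}.

It is natural to try to combine the two results, and to ask which Chern numbers are compatible with a \emph{K\"ahler} metric of negative sectional curvature. Here there are restrictions. The cotangent bundle of such a manifold is ample, so its Chern numbers obey the inequalities of Fulton--Lazarsfeld \cite{FL} and Yau \cite{Yau}, and further inequalities were found by Li \cite{Li}. Thus the hyperbolization problem in complex cobordism takes the following form: do the Chern numbers of negatively curved K\"ahler manifolds obey only inequalities, or are there also identities among them?

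The difficulty is a shortage of examples, since products, blowups, and projective bundles are never negatively curved. Compact ball quotients contribute a single ray, by Hirzebruch proportionality \cite{HirzebruchProp}. Other examples were found by Mostow--Siu \cite{MostowSiu} and Zheng \cite{Zheng, Zheng2} for $n = 2$, and by Deraux \cite{Deraux} for $n = 3$. For $n \ge 4$, the only other examples we know of in the literature are the covers of ball quotients branched over \emph{smooth} totally geodesic divisors constructed by Stover and Toledo \cite{ST}. These are also the manifolds studied in \cite{GH}, and Minemyer compared their Chern ratios with those of ball quotients \cite{Minemyer}. Together with ball quotients, they span a subspace of $\MU_{2n} \otimes \bbQ$ of dimension at most $n$; see Corollary~\ref{cor:Smooth}. The whole space has dimension $p(n)$, the number of partitions of $n$, so these examples do satisfy identities once $n \ge 4$. For instance, in dimension four all of them have
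\begin{equation}\label{eq:Four}
3 c_2^2 - 8 c_1 c_3 + 20 c_4 = 0.
\end{equation}

We show that negative curvature forces no such identity. Our metrics are \emph{very strongly negative} in the sense of Siu \cite[\S 2]{Siu}. This condition, recalled in \S\ref{ssec:Quotient}, implies that all sectional curvatures are negative.

\begin{thm}\label{thm:Main}
For every $n \ge 2$ there is a nonempty open convex cone $\calC \subset \MU_{2n} \otimes \bbR$ with the following property. If $\al \in \MU_{2n}$ lies in $\calC$, then every sufficiently divisible positive multiple of $\al$ is the class of a connected smooth projective variety that admits a K\"ahler metric of very strongly negative curvature.
\end{thm}

\begin{cor}\label{cor:Main}
Let $n \ge 2$.
\begin{enumerate}
\item No nonzero polynomial in the $p(n)$ Chern numbers vanishes on all smooth projective $n$-folds admitting a K\"ahler metric of negative sectional curvature.
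\item For every closed stably complex $2n$-manifold $M$, there are an integer $k \ge 1$ and connected smooth projective $n$-folds $Y_1, Y_2$, each with a K\"ahler metric of negative sectional curvature, such that $k [M] = [Y_1] - [Y_2]$ in $\MU_{2n}$.
\end{enumerate}
\end{cor}

\begin{rem}
A difference is unavoidable in the second statement, since a negatively curved K\"ahler $n$-fold has $(-1)^n c_1^n > 0$. Our solution of the hyperbolization problem is rational. We do not know whether one can always take $k = 1$.
\end{rem}

To leave the subspace spanned by the earlier examples, we allow the branch divisor to have crossings. The next theorem supplies the metrics. Its terms are defined in \S\ref{ssec:Basic}.

\begin{thm}\label{thm:Metric}
Let $X$ be a smooth compact ball quotient of dimension $n \ge 2$ and $D$ an orthogonal arrangement of totally geodesic divisors on $X$. Then every branched cover of $(X, D)$, of any type, admits a K\"ahler metric of very strongly negative curvature.
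\end{thm}

When the branch divisor is smooth this is a theorem of Zheng \cite[Thm.~1]{Zheng}, extending the method of Mostow and Siu. Zheng also treated certain surfaces whose branch curves cross \cite{Zheng2}. For orthogonal arrangements in general, Gromov's gluing argument gives a singular metric of negative curvature; see \cite[\S 4.4]{Gromov} and \cite{Allcock}. Theorem~\ref{thm:Metric} replaces it with a smooth K\"ahler metric, with no hypothesis on the branching orders or on the width of a collar around $D$.

We now outline the proofs. The ball is a K\"ahler quotient of the flat space $\bbC^{n,1}$ by a timelike circle action, and mutually orthogonal hyperplanes come from a splitting of $\bbC^{n,1}$ as a product. A branched cover replaces some of the factors $\bbC$ by cones of angle greater than $2\pi$. In \S\ref{sec:Metric} we round off each cone to a nonpositively curved surface, one factor at a time, and then pass to the quotient. Because the circle is timelike, the quotient is more negatively curved than the product.

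The existence of the covers rests on the theorem of Stover and Toledo \cite{ST} that certain central extensions of arithmetic lattices are residually finite. It makes the class of each totally geodesic divisor as divisible as we like in a finite cover. The Chern numbers of a branched cover are computed in \S\ref{sec:Chern}: they are combinations of values of symmetric polynomials at the reciprocals of the branching orders. A point where $n$ divisors cross is then enough to detect every symmetric polynomial of degree $n$. Finally, in \S\ref{sec:Arith} and \S\ref{sec:Proofs} we place $p(n)$ disjoint configurations in one ball quotient, and branch over a prescribed fraction of the lifts of one divisor from each. The Chern numbers depend affinely on these fractions, which produces the open cone.

\section{Orthogonal arrangements, branched covers, and Chern numbers}\label{sec:Chern}

\subsection{Basic objects}\label{ssec:Basic}

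Fix $n \ge 2$. Let $V = \bbC^{n+1}$ carry a hermitian form $h$ of signature $(n,1)$, linear in the first variable, and write $h(x) = h(x,x)$. The ball $\bbB^n \subset \bbP(V)$ is the set of negative lines. A positive vector $v$ defines the hyperplane $H_v = \{[x] \in \bbB^n : h(x,v) = 0\}$. If $H_v$ and $H_w$ have a common point, then
\begin{equation}\label{eq:Meet}
|h(v,w)|^2 \le h(v) h(w),
\end{equation}
and they meet orthogonally precisely when $h(v,w) = 0$. By a \emph{ball quotient} we always mean $X = \Gam \bs \bbB^n$ with $\Gam < \PU(n,1)$ a torsion-free cocompact lattice.

\begin{defn}\label{def:Arr}
An \emph{orthogonal arrangement} on $X$ is a tuple $D = (D_1, \dots, D_r)$ of smooth totally geodesic divisors such that, for $i \ne j$, the divisors $D_i$ and $D_j$ are orthogonal at each common point. Each $D_i$ may be disconnected or empty.
\end{defn}

The union of the $D_i$ has simple normal crossings. Its preimage in $\bbB^n$ is a locally finite family of hyperplanes, any two of which are disjoint or orthogonal.

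\begin{defn}\label{def:Cover}
Let $d = (d_1, \dots, d_r)$ be a tuple of positive integers. A \emph{branched cover of $(X,D)$ of type $d$} is a finite holomorphic map $\pi : Y \to X$, with $Y$ a connected smooth projective $n$-fold, that has the following local form. If $y \in Y$ and $D_{i_1}, \dots, D_{i_k}$ are the divisors through $\pi(y)$, then there are coordinates centered at $y$ and $\pi(y)$ in which these divisors are the first $k$ coordinate hyperplanes and
\[
\pi(u_1, \dots, u_n) = \big(u_1^{d_{i_1}}, \dots, u_k^{d_{i_k}}, u_{k+1}, \dots, u_n\big).
\]
\end{defn}

Two local equations for a smooth divisor differ by a unit, and units have local roots. Hence the germ of $\pi$ at $y$ is determined up to isomorphism by $\pi(y)$, $D$, and $d$.

\subsection{Chern numbers of branched covers}\label{ssec:Formula}

Let $\calS_n$ be the space of symmetric polynomials over $\bbQ$ in $n+1$ variables that are homogeneous of degree $n$. It has dimension $p(n)$. A basis consists of the products $s_\lam = \prod_j s_{\lam_j}$ of power sums, where $\lam$ runs over the partitions of $n$. Writing $f \in \calS_n$ in terms of elementary symmetric functions and substituting Chern classes defines a Chern number $f[Y]$. By the theorem of Milnor and Novikov, $\MU_{2n}$ is torsion-free and this pairing identifies $\MU_{2n} \otimes \bbQ$ with the dual space $\calS_n^*$; see \cite{Stong}.

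Let $x_1, \dots, x_r$ be variables. For $J \subseteq \{1, \dots, r\}$ with $|J| \le n$, let $f(x_J)$ denote the value of $f$ when $|J|$ of its arguments are the $x_j$ with $j \in J$ and all the others equal $1$. For $|I| \le n$, set
\[
\Del_I f(x) = \sum_{J \subseteq I} (-1)^{|I| - |J|} f(x_J).
\]
Then $\Del_I f$ involves only the $x_i$ with $i \in I$, and it vanishes if one of them equals $1$. M\"obius inversion gives
\begin{equation}\label{eq:Mobius}
f(x_J) = \sum_{I \subseteq J} \Del_I f(x).
\end{equation}

On a ball quotient $X$, put $L = K_X/(n+1) \in H^2(X, \bbQ)$. This class is a positive multiple of the K\"ahler class, and $c(X) = (1 - L)^{n+1}$ in rational cohomology \cite{HirzebruchProp}. Given an orthogonal arrangement, write $D_I = \bigcap_{i \in I} D_i$, with $D_\nil = X$, and define
\[
v_I = \int_{D_I} L^{n - |I|} \in \bbQ.
\]
This number is positive unless $D_I$ is empty. The following computation is in the style of Hirzebruch's work on ramified coverings \cite{HirzebruchRam}.

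\begin{prop}\label{prop:Formula}
Let $\pi : Y \to X$ be a branched cover of $(X,D)$ of type $d$, and set $x_i = 1/d_i$. Then for all $f \in \calS_n$,
\[
f[Y] = \deg(\pi) \sum_{|I| \le n} (-1)^{n - |I|} v_I\, \Del_I f(x).
\]
\end{prop}

\begin{proof}
Let $R_i$ be the reduced preimage of $D_i$. It is smooth, and $\pi^* D_i = d_i R_i$. The local form of $\pi$ shows that $T_Y(-\log \sum R_i) = \pi^* T_X(-\log \sum D_i)$. The sequence
\[
0 \lra T_X\big({-\log \textstyle\sum D_i}\big) \lra T_X \lra \bigoplus_i \calO_{D_i}(D_i) \lra 0
\]
and its analogue on $Y$ therefore give
\[
\ch(T_Y) = \pi^*\Big( (n+1) e^{-L} - 1 + \sum_i \big(e^{x_i D_i} - e^{D_i}\big) \Big).
\]
Consequently, for $k \ge 1$, the $k$th power sum of the Chern roots of $Y$ is the pullback of
\begin{equation}\label{eq:PowerSum}
(n+1)(-L)^k + \sum_i (x_i^k - 1) D_i^k.
\end{equation}
Each component of $D_i$ is a compact ball quotient of dimension $n-1$ with the induced metric, so $K_{D_i} = n L|_{D_i}$. Adjunction gives $D_i^2 = (-L) D_i$.

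It suffices to treat $f = s_\lam$. Multiply the classes \eqref{eq:PowerSum} for $k = \lam_1, \lam_2, \dots$ and remove repeated factors using $D_i^2 = (-L) D_i$. The result has the form
\[
\sum_{|I| \le n} b_I\, (-L)^{n - |I|} \prod_{i \in I} D_i.
\]
The coefficients $b_I$ are those obtained by expanding
\[
\prod_j \Big( n + 1 + \sum_i (x_i^{\lam_j} - 1) e_i \Big) = \sum_I b_I \prod_{i \in I} e_i
\]
in commuting variables subject to $e_i^2 = e_i$. Given $J$ with $|J| \le n$, set $e_i = 1$ for $i \in J$ and $e_i = 0$ otherwise. This gives $s_\lam(x_J) = \sum_{I \subseteq J} b_I$, so $b_I = \Del_I s_\lam(x)$ by \eqref{eq:Mobius}. Integrating over $Y$ finishes the proof.
\end{proof}

\subsection{Smooth branch divisors}\label{ssec:Smooth}

The next result explains why crossings are needed.

\begin{cor}\label{cor:Smooth}
Ball quotients and their branched covers along pairwise disjoint totally geodesic divisors span a subspace of $\MU_{2n} \otimes \bbQ$ of dimension at most $n$. When $n = 4$, they all satisfy \eqref{eq:Four}.
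\end{cor}

\begin{proof}
Only sets with $|I| \le 1$ contribute in Proposition~\ref{prop:Formula}. Hence $f[Y] = 0$ whenever the polynomial $g_f(x) = f(x, 1, \dots, 1)$ is zero. Now $g_f$ has degree at most $n$, and Euler's identity together with the symmetry of $f$ gives $(n+1) g_f'(1) = n\, g_f(1)$. So the linear map $f \mapsto g_f$ has rank at most $n$, and the classes in question annihilate its kernel.

For $n = 4$, the elementary symmetric functions of $(x,1,1,1,1)$ of degrees one through four are $x+4$, $4x+6$, $6x+4$, and $4x+1$. Since
\[
3(4x+6)^2 - 8(x+4)(6x+4) + 20(4x+1) = 0,
\]
the identity \eqref{eq:Four} follows.
\end{proof}

\begin{rem}
If $f$ corresponds to the left side of \eqref{eq:Four}, then $f(x_1, x_2, 1, 1, 1) = 3(x_1 - 1)^2 (x_2 - 1)^2$. A fourfold branched with orders $d_1, d_2 \ge 2$ over two divisors that cross thus has
\[
3 c_2^2 - 8 c_1 c_3 + 20 c_4 = 3 \deg(\pi)\, v_{\{1,2\}} \Big(1 - \frac{1}{d_1}\Big)^2 \Big(1 - \frac{1}{d_2}\Big)^2 > 0.
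\]
\end{rem}

\subsection{Independence}\label{ssec:Indep}

Consider an arrangement $(D_1, \dots, D_n)$ whose $n$ divisors have a common point, so that $v_I > 0$ for every $I \subseteq \{1, \dots, n\}$. For a tuple $d$ of $n$ positive integers, define $w(d) \in \calS_n^*$ by
\begin{equation}\label{eq:w}
w(d)(f) = \sum_{I \ni n} (-1)^{n - |I|} v_I\, \Del_I f(1/d_1, \dots, 1/d_n).
\end{equation}
This is the part of the formula in Proposition~\ref{prop:Formula} that is due to branching over $D_n$.

\begin{lem}\label{lem:Span}
The functionals $w(d)$ span $\calS_n^*$.
\end{lem}

\begin{proof}
Suppose that $w(d)(f) = 0$ for all $d$. The points $(1/d_1, \dots, 1/d_n)$ are Zariski dense, so
\[
\sum_{I \ni n} (-1)^{n - |I|} v_I\, \Del_I f(x) = 0
\]
as a polynomial in $x_1, \dots, x_n$. Fix $J \ni n$ and set $x_i = 1$ for $i \notin J$. Only the terms with $I \subseteq J$ survive. Since $v_J \ne 0$, induction on $|J|$ shows that $\Del_J f = 0$ for every $J \ni n$. By \eqref{eq:Mobius},
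\[
f(x_1, \dots, x_n, 1) - f(x_1, \dots, x_{n-1}, 1, 1) = \sum_{J \ni n} \Del_J f(x) = 0.
\]
Thus $f(x_1, \dots, x_n, 1)$ does not depend on $x_n$, and by symmetry it is constant. Homogeneity makes $f$ a multiple of $x_{n+1}^n$, and symmetry then forces $f = 0$.
\end{proof}

\section{Negatively curved metrics}\label{sec:Metric}

This section proves Theorem~\ref{thm:Metric}. No arithmetic is involved.

\subsection{The curvature of a quotient}\label{ssec:Quotient}

If a real function $\Phi$ has nondegenerate complex Hessian $(\Phi_{\al \bar\beta})$, possibly indefinite, then the curvature tensor of this Hessian is
\begin{equation}\label{eq:Curv}
R_{\al \bar\beta \gam \bar\del} = -\Phi_{\al \bar\beta \gam \bar\del} + \sum_{\rho, \sig} \Phi^{\rho \bar\sig}\, \Phi_{\al \gam \bar\sig}\, \Phi_{\bar\beta \bar\del \rho}.
\end{equation}
A tensor $R$ with these symmetries defines a hermitian form on $(1,1)$-vectors $\xi$, namely
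\[
Q_R(\xi) = \sum R_{\al \bar\beta \gam \bar\del}\, \xi^{\al \bar\beta}\, \conj{\xi^{\del \bar\gam}}.
\]
A K\"ahler metric is \emph{very strongly negative} if $Q_R$ is negative definite at every point. The sectional curvature of the plane spanned by $X + \conj{X}$ and $X' + \conj{X'}$ is a positive multiple of $Q_R(X \otimes \conj{X'} - X' \otimes \conj{X})$, so it is then negative \cite[\S 2]{Siu}.

For a hermitian form $A$, set
\[
(A \circ A)_{\al \bar\beta \gam \bar\del} = A_{\al \bar\beta} A_{\gam \bar\del} + A_{\al \bar\del} A_{\gam \bar\beta}.
\]
If $A$ is positive definite, then in an $A$-orthonormal basis
\begin{equation}\label{eq:AA}
Q_{A \circ A}(\xi) = \Big| \sum_\al \xi^{\al \bar\al} \Big|^2 + \sum_{\al, \beta} \big| \xi^{\al \bar\beta} \big|^2,
\end{equation}
which is also positive definite.

The following is a form of O'Neill's formula \cite{ONeill} for a K\"ahler quotient. We give the proof because the sign, in indefinite signature, is the whole point.

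\begin{lem}\label{lem:Quotient}
Let $\Psi$ be a smooth real function near the origin of $\bbC^n \times \bbC$, with coordinates $(z, \zeta)$, that depends on $\zeta$ only through $t = \zeta + \bar\zeta$. Put $Z = \partial / \partial \zeta$ and $M = Z \Psi$, and let $G$ be the complex Hessian of $\Psi$, with curvature $R^G$. Assume that, at the origin,
\begin{enumerate}
\item $\nu = -G(Z,Z)$ is positive, and
\item $G$ is positive definite on the $G$-orthogonal complement $T$ of $Z$.
\end{enumerate}
Let $b = -M(0)$, and let $\Phi(z)$ be the value of $\Psi(z,t) + bt$ at its critical point in $t$ near $0$. Then $\Phi$ is a K\"ahler potential near $z = 0$. Identifying $T$ with $\bbC^n$ by projection, the metric of $\Phi$ at $0$ is $G|_T$, and its curvature there is
\[
R^G|_T - \frac{1}{\nu}\, A \circ A,
\]
where $A$ is the restriction to $T$ of the complex Hessian of $M$.
\end{lem}

\begin{proof}
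We have $G(\,\cdot\,, Z) = \partial M$, so $T = \ker \partial M$ and $\partial M / \partial t = -\nu$ at the origin. In particular $\Phi$ is well defined and smooth.

Replacing $\zeta$ by $\zeta - \chi(z)$, with $\chi$ holomorphic and $\chi(0) = 0$, leaves $Z$ unchanged and alters $\Phi$ by a pluriharmonic function. It adds $-2\nu \re \chi + O(|z|\,|\chi|)$ to the restriction of $M$ to the slice $\{\zeta = 0\}$. By choosing first the linear part of $\chi$ and then its quadratic part, we may assume that the slice is tangent to $T$ and that
\begin{equation}\label{eq:Normal}
M(z,0) + b = A(z,z) + O(|z|^3).
\end{equation}
The critical point is then $t = A(z,z)/\nu + O(|z|^3)$, and Taylor expansion in $t$ gives
\[
\Phi(z) = \Psi(z,0) + \frac{A(z,z)^2}{2\nu} + O(|z|^5).
\]
So the metric of $\Phi$ at $0$ is $G|_T$. By \eqref{eq:Curv}, its curvature at $0$ is that of the potential $\Psi(z,0)$ minus $\nu^{-1} A \circ A$.

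It remains to compare the curvature of $\Psi(z,0)$ with $R^G|_T$. At the origin $G$ is block diagonal, and for indices $\al, \gam$ in the $z$ directions \eqref{eq:Normal} gives $\Psi_{\al \gam \bar\zeta} = M_{\al \gam} = 0$. Hence the $\zeta$ direction contributes nothing to the sum in \eqref{eq:Curv}, and the two tensors agree.
\end{proof}

\subsection{Rounding a cone}\label{ssec:Cone}

We describe rotationally symmetric surfaces by their momentum profiles, as in \cite{HwangSinger}. Fix $a > 0$ and an integer $d \ge 2$. Choose a smooth convex function $\Theta : [-a, \infty) \to [0, \infty)$ with
\[
\Theta(\mu) = \frac{\mu + a}{d} \quad \text{near } \mu = -a, \qquad\qquad \Theta(\mu) = \mu \quad \text{for } \mu \ge 2a.
\]
The two lines cross at $\mu = a/(d-1) \in (0, a]$, so one can take a smoothing of their maximum. Convexity gives $1/d \le \Theta' \le 1$ and
\begin{equation}\label{eq:Theta}
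\mu \le \Theta(\mu) \le \frac{\Theta(\mu)}{\Theta'(\mu)} \le \mu + a.
\end{equation}

Let $\mu(\tau)$, for $\tau > 0$, be the solution of $\tau \mu'(\tau) = \Theta(\mu(\tau))$ that equals $\tau$ for $\tau \ge 2a$. It is increasing, and $\mu(\tau) = -a + C \tau^{1/d}$ for small $\tau$, with $C > 0$. We put $\mu(0) = -a$. For $\tau \le 2a$, both $\tau$ and $\mu(\tau)$ lie in $[-a, 2a]$, so for all $\tau$ we have
\begin{equation}\label{eq:MuTau}
|\mu(\tau) - \tau| \le 3a.
\end{equation}
Define
\[
\psi(\tau) = \int_{2a}^{\tau} \frac{\mu(\sig) - \sig}{\sig}\, d\sig,
\qquad
\varphi(u) = |u|^{2d} + \psi\big(|u|^{2d}\big) + a \log |u|^{2d}.
\]
Note that $\psi(\tau) = 0$ for $\tau \ge 2a$.

\begin{lem}\label{lem:Cone}
The function $\varphi$ extends smoothly to $\bbC$ and is the potential of a K\"ahler metric $G_0$. Put $Z_0 = (u/d)\, \partial / \partial u$, and regard $\mu = \mu(|u|^{2d})$ as a smooth function on $\bbC$. Then:
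\begin{enumerate}
\item $Z_0 \varphi = \mu + a$ and $G_0(Z_0, Z_0) = \Theta(\mu)$;
\item the complex Hessian of $\mu$ is $\Theta'(\mu)\, G_0$;
\item the curvature of $G_0$ is $R_{u \bar u u \bar u} = -\Theta''(\mu)\, \varphi_{u \bar u}^2 \le 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Near $u = 0$ we have $\mu = -a + C |u|^2$ and $\varphi = C d\, |u|^2 + \text{const}$. For $u \ne 0$, use the local coordinate $\eta = d \log u$. Then $Z_0 = \partial / \partial \eta$, and both $\partial / \partial \eta$ and $\partial / \partial \bar\eta$ act on functions of $\tau = |u|^{2d}$ as $\tau\, \partial / \partial \tau$. Therefore
\[
\varphi_\eta = \mu + a, \qquad \varphi_{\eta \bar\eta} = \Theta, \qquad \mu_{\eta \bar\eta} = \Theta' \Theta, \qquad (\log \Theta)_{\eta \bar\eta} = \Theta'' \Theta.
\]
These identities give the three statements for $u \ne 0$, and they hold at $u = 0$ by continuity.
\end{proof}

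\subsection{Proof of Theorem~\ref{thm:Metric}}\label{ssec:MetricProof}

Let $\pi : Y \to X$ be a branched cover of $(X,D)$ of type $d$. We may discard the divisors with $d_i = 1$. Choose a unit normal vector $v$ for each hyperplane in $\bbB^n$ lying over one of the $D_i$. Call the set of these vectors $\calH$, and let $d_v \ge 2$ be the branching order attached to $v$. For $[x] \in \bbB^n$, set
\[
\sig_v([x]) = \frac{|h(x,v)|^2}{-h(x)}.
\]
This is $\sinh^2$ of the distance from $[x]$ to $H_v$, suitably normalized. By local finiteness and cocompactness there is an $\ep > 0$ such that, at each point of $\bbB^n$, the hyperplanes with $\sig_v < \ep$ meet pairwise. Their normals are then orthonormal, so there are at most $n$ of them. Fix
\[
0 < a \le \min\Big\{ \frac{\ep}{8}, \frac{1}{16 n} \Big\}.
\]
For each branching order that occurs, choose $\Theta$, $\mu$, $\psi$, and $\varphi$ as in \S\ref{ssec:Cone}. We indicate by a subscript the functions belonging to a given hyperplane.

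\subsubsection{The metric away from the branch locus}

For $x \in V$ with $h(x) \le -1/2$ and $h(x,v) \ne 0$ for all $v \in \calH$, define
\[
\Psi(x) = h(x) + \sum_{v \in \calH} \psi_v\big(|h(x,v)|^2\big).
\]
The term indexed by $v$ vanishes unless $\sig_v([x]) < 4a \le \ep/2$, so the sum is locally finite. For any negative vector $x$ with $h(x,v) \ne 0$ for all $v \in \calH$, put
\[
\Phi(x) = \sup \big\{ \Psi(e^{t/2} x) + t \ :\ t \in \bbR,\ h(e^{t/2} x) \le -1/2 \big\}.
\]
We will see below that $\Phi$ is finite and smooth. It is invariant under the preimage of $\Gam$ in $\U(n,1)$, and $\Phi(\lam x) = \Phi(x) - \log |\lam|^2$ for $\lam \in \bbC^\times$. So $\omega = i \partial \bar\partial \Phi$ descends to a closed $(1,1)$-form on the complement of the $D_i$ in $X$. We claim that $\pi^* \omega$ extends to a very strongly negative K\"ahler metric on $Y$. This is a local statement.

\subsubsection{The local model}

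Fix $y \in Y$ and a lift $q \in \bbB^n$ of $\pi(y)$. Let $v_1, \dots, v_k$ be the elements of $\calH$ with $\sig_v(q) < \ep$, and let $d_1, \dots, d_k$ now denote their branching orders. On a small neighborhood of $q$, every other $v \in \calH$ has $\sig_v > \ep/2$, and so it does not contribute to $\Psi$.

Let $V'$ be the orthogonal complement of $v_1, \dots, v_k$, which has signature $(n-k, 1)$. Set $W = \bbC^k \times V'$, and define
\[
\varpi : W \lra V, \qquad \varpi(u, x') = \sum_{i=1}^k u_i^{d_i} v_i + x'.
\]
Let $Z$ be the sum of the vector fields $Z_i = (u_i/d_i)\, \partial / \partial u_i$ and the Euler vector field of $V'$. Its complex flow $e^{\zeta Z}$ covers multiplication by $e^\zeta$ on $V$.

Choose a point of $W$ over $q$. It has $x' \ne 0$, so we can take a small transversal $\Sigma$ to $Z$ through this point by requiring $x'$ to lie in an affine hyperplane of $V'$ not containing $0$. The map $\Sigma \to \bbB^n$ induced by $\varpi$ has the local form in Definition~\ref{def:Cover}. We may therefore identify $\Sigma$ with a neighborhood of $y$ in $Y$.

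On $W$ consider the smooth function
\[
\wt\Psi(u, x') = \sum_{i=1}^k \varphi_i(u_i) + h(x').
\]
It is invariant under $e^{\zeta Z}$ for imaginary $\zeta$. For $w \in \Sigma$ and $t \in \bbR$, put
\[
F(w,t) = \wt\Psi\big(e^{tZ/2} w\big) + (1 - ka)\, t.
\]
If all coordinates $u_i$ of $w$ are nonzero and $h(e^{t/2} \varpi(w)) \le -1/2$, then the definition of $\varphi_i$ gives
\begin{equation}\label{eq:Compare}
F(w,t) = \Psi\big(e^{t/2} \varpi(w)\big) + t + a \sum_{i=1}^k \log |u_i|^{2 d_i}.
\end{equation}
For every $w \in \Sigma$, Lemma~\ref{lem:Cone} gives
\begin{equation}\label{eq:Ft}
F_t = 1 + \sum_i \mu_i + h(x'), \qquad F_{tt} = \sum_i \Theta_i + h(x').
\end{equation}
Here $\Theta_i = \Theta_i(\mu_i)$, and the right sides are evaluated at $e^{tZ/2} w$. If $x$ is the image of this point in $V$, then $h(x) = \sum |u_i|^{2 d_i} + h(x')$. So \eqref{eq:Theta}, \eqref{eq:MuTau}, and $ka \le 1/16$ give
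\[
\big| F_t - 1 - h(x) \big| \le \frac{3}{16}, \qquad F_{tt} \le h(x) + \frac{1}{4}.
\]
On the half-line of those $t$ for which $h(x) \le -1/2$, it follows that $F_{tt} \le -1/4$, and that $F_t > 0$ at the endpoint. Hence $F(w, \cdot\,)$ attains its maximum on this half-line at a unique interior point, which is a nondegenerate critical point.

The maximum value $\wt\Phi(w)$ is thus a smooth function on all of $\Sigma$. By \eqref{eq:Compare}, it differs from the pullback of $\Phi$ by a pluriharmonic function away from the branch locus. This proves that $\Phi$ is smooth and that $\pi^* \omega$ extends smoothly to $\Sigma$ as $i \partial \bar\partial \wt\Phi$.

\subsubsection{Positivity and curvature}

Let $(u, x') \in W$ be the point on the orbit of $y$ at which the maximum is attained. We apply Lemma~\ref{lem:Quotient} to $\wt\Psi$ at this point, in coordinates given by $\Sigma$ and the flow of $Z$, with $b = 1 - ka$. Write $G_i$ for the metric with potential $\varphi_i$. We have $M = \sum (\mu_i + a) + h(x')$, so by Lemma~\ref{lem:Cone} the complex Hessians of $\wt\Psi$ and $M$ are, respectively,
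\begin{equation}\label{eq:Hessians}
G_1 \oplus \dots \oplus G_k \oplus h|_{V'}
\qquad \text{and} \qquad
\Theta_1' G_1 \oplus \dots \oplus \Theta_k' G_k \oplus h|_{V'}.
\end{equation}
Put $\kappa = -h(x')$. The equation $F_t = 0$ says that $\kappa = 1 + \sum \mu_i$. Since $ka < 1$, the inequalities \eqref{eq:Theta} give
\begin{equation}\label{eq:Key}
0 \le \sum_i \Theta_i \le \sum_i \frac{\Theta_i}{\Theta_i'} \le \sum_i \mu_i + ka < \kappa.
\end{equation}
In particular, $\nu = -G(Z,Z) = \kappa - \sum \Theta_i$ is positive.

Next we show that both forms in \eqref{eq:Hessians} are positive definite on $T = Z^\perp$. Let $X = (X_1, \dots, X_k, X') \in T$, and write $X' = c x' + X''$ with $h(X'', x') = 0$. As $x'$ is negative, $h(X'') > 0$ unless $X'' = 0$. The condition $G(X, Z) = 0$ reads
\[
\kappa c = \sum_i G_i(X_i, Z_i).
\]
Take either $\theta_i = 1$ for all $i$, or $\theta_i = \Theta_i'$ for all $i$, and put $S = \sum \theta_i G_i(X_i, X_i)$. Since $G_i(Z_i, Z_i) = \Theta_i$, the Cauchy--Schwarz inequality gives $\kappa^2 |c|^2 \le S \sum \Theta_i / \theta_i$. The value of the corresponding form on $X$ is therefore
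\[
S - \kappa |c|^2 + h(X'') \ \ge\ \Big( 1 - \frac{1}{\kappa} \sum_i \frac{\Theta_i}{\theta_i} \Big) S + h(X'').
\]
The coefficient of $S$ is positive by \eqref{eq:Key}. If the right side vanishes, then all $X_i$ and $X''$ are zero, so $c = 0$ and $X = 0$.

Thus Lemma~\ref{lem:Quotient} applies, and the form $A$ in its statement is positive definite. The extension of $\pi^* \omega$ is positive at $y$, with curvature $R = R^G|_T - \nu^{-1} A \circ A$. Now $G$ is the product of the surfaces $(\bbC, G_i)$ and a flat factor. Writing $\xi^{i \bar\imath}$ for the component of $\xi$ along $\partial / \partial u_i \otimes \partial / \partial \bar u_i$, Lemma~\ref{lem:Cone} yields
\[
Q_R(\xi) = -\sum_{i=1}^k \Theta_i''\, \big| (\varphi_i)_{u_i \bar u_i}\, \xi^{i \bar\imath} \big|^2 - \frac{1}{\nu}\, Q_{A \circ A}(\xi).
\]
Each $\Theta_i$ is convex, so \eqref{eq:AA} shows that $Q_R(\xi) < 0$ for $\xi \ne 0$. Since $y$ was arbitrary, Theorem~\ref{thm:Metric} is proved. \qed

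\section{Arrangements on arithmetic ball quotients}\label{sec:Arith}

\subsection{The lattices}\label{ssec:Lattices}

Let $F = \bbQ(\sqrt{2})$ and $E = F(i) \subset \bbC$. On $E^{n+1} \subset V$ take the form
\[
h(z) = |z_1|^2 + \dots + |z_n|^2 - \sqrt{2}\, |z_{n+1}|^2.
\]
It has signature $(n,1)$, and it becomes positive definite under the embeddings of $E$ that send $\sqrt{2}$ to $-\sqrt{2}$. Put $\Lam = \calO_E^{n+1}$. For $N \ge 3$, let $\Gam(N)$ be the group of isometries of $(\Lam, h)$ that act trivially on $\Lam / N \Lam$.

The group $\Gam(N)$ is torsion-free. A scalar isometry of $\Lam$ is a root of unity, so $\Gam(N)$ embeds in $\PU(n,1)$. Its image is a cocompact congruence arithmetic lattice of simple type, and we write $X(N) = \Gam(N) \bs \bbB^n$. By a theorem of Kazhdan \cite{Kazhdan}, $b_1(X(N)) > 0$ for all sufficiently divisible $N$.

For a positive vector $v \in \Lam$, the stabilizer of $v$ in $\Gam(N)$ is an arithmetic subgroup of the anisotropic group $\U(v^\perp)$. So it acts cocompactly on $H_v$, and the image $D_v$ of $H_v$ in $X(N)$ is a compact immersed totally geodesic divisor.

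\subsection{Disjoint frames}\label{ssec:Frames}

The passage to a deep congruence subgroup in the next lemma is a standard device that goes back to Millson \cite{Millson}.

\begin{lem}\label{lem:Frames}
Let $m \ge 1$. There are positive vectors $v_{j,i} \in \Lam$, for $1 \le j \le m$ and $1 \le i \le n$, such that the following hold for all sufficiently large $N$, where $D_{j,i} = D_{v_{j,i}}$.
\begin{enumerate}
\item The $D_{j,i}$ form an orthogonal arrangement on $X(N)$.
\item For each $j$, the divisors $D_{j,1}, \dots, D_{j,n}$ have a common point.
\item If $j \ne j'$, then $D_{j,i} \cap D_{j',i'} = \nil$ for all $i$ and $i'$.
\item Every element of $\Gam(N)$ that preserves $H_{v_{j,i}}$ fixes $v_{j,i}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_1, \dots, e_n$ be the first $n$ standard basis vectors. Let $g_t \in \U(n,1)$ be the one-parameter group of hyperbolic translations in the plane spanned by $e_1 + \dots + e_n$ and the last basis vector. Then
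\[
h(g_t e_i, e_{i'}) = \del_{i i'} + \frac{\cosh t - 1}{n}.
\]
Fix $t$ with $\cosh t > n + 1$. For $j \ne j'$ we get $|h(g_{jt} e_i, g_{j't} e_{i'})| > 1$ for all $i$ and $i'$. The isometries of $(E^{n+1}, h)$ are dense in $\U(n,1)$, so we can perturb each $g_{jt}$ to such an isometry while keeping these inequalities. Apply the perturbed elements to the $e_i$ and clear denominators. We obtain vectors $v_{j,i} \in \Lam$ such that distinct vectors with the same $j$ are orthogonal, while any two with different $j$ violate \eqref{eq:Meet}. Statement (2) follows, since $n$ mutually orthogonal hyperplanes have a common point.

Let $v$ and $w$ be two of these vectors, possibly equal, and suppose that $H_v$ meets $H_{\gam w}$ for some $\gam \in \Gam(N)$. By \eqref{eq:Meet}, $|h(v, \gam w)|^2 \le h(v) h(w)$. The conjugate inequality holds at the definite place by Cauchy--Schwarz. Hence all conjugates of
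\[
h(v, \gam w) - h(v, w) \in N \calO_E
\]
are bounded independently of $N$ and $\gam$. For large $N$ this forces $h(v, \gam w) = h(v, w)$.

If $v = w$, then $h(v, \gam v) = h(v)$. This gives $h(\gam v - v) = 0$, and so $\gam v = v$ because $h$ is anisotropic over $E$. Thus $D_v$ is embedded and (4) holds. If $v \ne w$ have the same index $j$, then $h(v, \gam w) = 0$, so the intersection is orthogonal. If their indices $j$ differ, we contradict \eqref{eq:Meet}. This proves (1) and (3).
\end{proof}

\begin{lem}\label{lem:Components}
Fix $N$ as in Lemma~\ref{lem:Frames}, and let $e \ge 1$. There is a multiple $N'$ of $N$ such that, for all $j$ and $i$, the number of components of the preimage of $D_{j,i}$ in $X(N')$ is divisible by $e$.
\end{lem}

\begin{proof}
Let $v = v_{j,i}$. By Lemma~\ref{lem:Frames}(4), the components correspond to the orbits of $\Gam(N')$ on $\Gam(N) v$, and $\Gam(N)$ permutes them transitively. Let $q$ be a prime and suppose that $q^k$ divides $N'$. Then the set of components maps equivariantly onto the $\Gam(N)$-orbit of $v$ in $\Lam / q^k \Lam$. So the number of components is divisible by the size of this orbit, and hence by the size of the orbit of $v$ in $\Lam / q^k \Lam$ under the normal subgroup $\Gam(Nq)$.

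That subgroup acts on $\Lam / q^k \Lam$ through a $q$-group, so the latter size is a power of $q$. It tends to infinity with $k$, because a lattice cannot have a finite orbit of hyperplanes. It is therefore enough to make $N'$ divisible by a high power of each prime factor of $e$.
\end{proof}

\subsection{Existence of branched covers}\label{ssec:Exist}

We use the following case of the main theorem of Stover and Toledo.

\begin{thm}[Thm.~1.2 of \cite{ST}]\label{thm:ST}
Let $\Gam \bs \bbB^n$ be a smooth compact ball quotient, $n \ge 2$, with $\Gam$ a congruence arithmetic lattice of simple type. Suppose that $\phi \in H^2(\Gam, \bbZ)$ is in the span of the Poincar\'e duals of totally geodesic divisors. Then for every $d \ge 2$, the central extension of $\Gam$ by $\bbZ/d$ classified by the reduction of $\phi$ is residually finite.
\end{thm}

In \cite{ST}, congruence lattices are defined using the group of unitary similitudes. Every $\Gam(N)$ contains such a lattice. Indeed, by Chevalley's theorem \cite{Chevalley} there is a multiple $N_1$ of $N$ such that each unit of $\calO_F$ congruent to $1$ modulo $N_1$ is the square of a unit congruent to $1$ modulo $N$. A similitude preserving $\Lam$ and congruent to $1$ modulo $N_1$ is then a scalar multiple of an element of $\Gam(N)$.

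The deduction below is the one made in \cite[\S 2]{ST} for a smooth divisor, applied to several divisors at once.

\begin{prop}\label{prop:Exist}
Let $D = (D_1, \dots, D_r)$ be an orthogonal arrangement on $X(N)$. Then $(X(N), D)$ has a branched cover of every type $d$.
\end{prop}

\begin{proof}
Pass to a finite unramified cover whose group is a congruence lattice in the sense of \cite{ST}, and apply Theorem~\ref{thm:ST} to the pullback of the class of $D_i$. A residually finite central extension by $\bbZ / d_i$ has a finite index subgroup that meets the kernel trivially, so it splits over a finite index subgroup of the base. Doing this for each $i$ gives a finite unramified cover $X' \to X(N)$ such that the class of the preimage $D_i'$ of $D_i$ is divisible by $d_i$ in $H^2(X', \bbZ)$ for all $i$.

Write $[D_i'] = d_i \beta_i$. The image of $\beta_i$ in the vector space $H^2(X', \calO)$ is zero, so $\beta_i$ is the Chern class of a holomorphic line bundle. Since $\Pic^0(X')$ is divisible, there is a line bundle $L_i$ with $L_i^{\otimes d_i} \cong \calO(D_i')$. Let $s_i$ be a section of $\calO(D_i')$ with divisor $D_i'$, and consider
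\[
\Big\{ (w_1, \dots, w_r) \in \bigoplus_i L_i \ :\ w_i^{\otimes d_i} = s_i \ \text{ for all } i \Big\}.
\]
The $D_i'$ are smooth and cross normally, so this variety is smooth and its map to $X(N)$ has the local form in Definition~\ref{def:Cover}. It is finite over $X(N)$, hence projective. Any connected component is a branched cover of type $d$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:Main} and Corollary~\ref{cor:Main}}\label{sec:Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Apply Lemma~\ref{lem:Frames} with $m = p(n)$. Fix $N$ large enough for that lemma and divisible enough that $X = X(N)$ has $b_1(X) > 0$. For $I \subseteq \{1, \dots, n\}$, let $v^j_I > 0$ be the number attached in \S\ref{ssec:Formula} to the arrangement $(D_{j,1}, \dots, D_{j,n})$. Let $w^j(d)$ be the corresponding functional \eqref{eq:w}.

By Lemma~\ref{lem:Span}, for each fixed $j$ the functionals $w^j(d)$ span $\calS_n^*$. We can therefore choose tuples $d^1, \dots, d^m$, one after another, so that the vectors
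\[
w_j = w^j(d^j), \qquad 1 \le j \le m,
\]
form a basis of $\calS_n^* = \MU_{2n} \otimes \bbQ$. Put $x^j = (1/d^j_1, \dots, 1/d^j_n)$, and define $w_0 \in \calS_n^*$ by
\[
w_0(f) = (-1)^n f(1, \dots, 1) \int_X L^n + \sum_{j=1}^m \ \sum_{\nil \ne I \subseteq \{1, \dots, n-1\}} (-1)^{n - |I|} v^j_I\, \Del_I f(x^j).
\]
The set
\[
P = \Big\{ w_0 + \sum_{j=1}^m t_j w_j \ :\ 0 < t_j < 1 \Big\}
\]
is an open parallelepiped in $\MU_{2n} \otimes \bbR$. Let $\calC$ be the set of positive multiples of its points. This is a nonempty open convex cone.

We first realize each rational point of $P$, up to a positive multiple. The coordinates $t_j$ of such a point are rational; let $e$ be a common denominator. Choose $N'$ as in Lemma~\ref{lem:Components}, and let $\del$ be the degree of the Galois cover $X' = X(N') \to X$. Define an orthogonal arrangement $D'$ on $X'$ as follows.
\begin{enumerate}
\item For $i < n$, let $D'_{j,i}$ be the full preimage of $D_{j,i}$.
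\item Let $D'_{j,n}$ be the union of a fraction $t_j$ of the components of the preimage of $D_{j,n}$. This is possible because $e$ divides the number of components.
\end{enumerate}
Divisors with different indices $j$ are disjoint, so the only nonempty intersections have the form $\bigcap_{i \in I} D'_{j,i}$ for a single $j$. If $n \notin I$, the integral of $L^{n - |I|}$ over this intersection is $\del\, v^j_I$. If $n \in I$, it is $t_j \del\, v^j_I$. To see this, note that the deck group preserves $L$ and each $D'_{j,i}$ with $i < n$, and permutes the components over $D_{j,n}$ transitively. So all of these components make the same contribution.

By Proposition~\ref{prop:Exist}, there is a branched cover $\pi : Y \to X'$ of order $d^j_i$ along $D'_{j,i}$ for all $j$ and $i$. It has a K\"ahler metric of very strongly negative curvature by Theorem~\ref{thm:Metric}. Proposition~\ref{prop:Formula} gives
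\[
[Y] = \del \deg(\pi) \Big( w_0 + \sum_{j=1}^m t_j w_j \Big).
\]

Now suppose that $\al \in \MU_{2n}$ lies in $\calC$. Since $P$ is open, some positive rational multiple of $\al$ lies in $P$. The construction above gives a variety $Y$ with $k_1 [Y] = k_0 \al$ for positive integers $k_0$ and $k_1$. This equality holds in $\MU_{2n}$ because that group is torsion-free. The map $Y \to X$ has nonzero degree, so $b_1(Y) \ge b_1(X) > 0$. Hence, for every $k \ge 1$, the variety $Y$ has a connected unramified cyclic cover of degree $k k_1$. This cover is projective, inherits a very strongly negative K\"ahler metric, and has class $k k_0 \al$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main}]
Consider a polynomial that vanishes on the Chern numbers of all negatively curved projective $n$-folds. By Theorem~\ref{thm:Main}, it vanishes at infinitely many points of each rational ray in $\calC$, hence on the whole ray. These rays are dense in the open set $\calC$, so the polynomial is zero. This proves (1).

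For (2), choose $\beta \in \MU_{2n}$ lying in $\calC$. Since $\calC$ is an open cone, after replacing $\beta$ by a large multiple we may assume that $\beta + [M]$ also lies in $\calC$. For sufficiently divisible $k$, Theorem~\ref{thm:Main} provides $Y_1$ and $Y_2$ with $[Y_1] = k(\beta + [M])$ and $[Y_2] = k \beta$. Then $k[M] = [Y_1] - [Y_2]$.
\end{proof}

\end{document}
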